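\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\asi}{\operatorname{asi}}
\newcommand{\chB}{\chi'_{\mathcal B}}
\newcommand{\cS}{\mathcal S}
\newcommand{\hM}{\widehat M}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[Vizing and Goldberg--Seymour for Borel multigraphs]{Vizing's Theorem and a Goldberg--Seymour Bound for Borel Multigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Vizing's bound $\Delta+1$ on the chromatic index of a simple graph is known to hold for measurable edge-colorings of graphings, and of Borel graphs with an arbitrary probability measure. For multigraphs, the known measurable bounds can exceed the ordinary chromatic index by a constant factor.

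We show that if a Borel multigraph of maximum degree $\Delta$ has an edge-coloring with $k\ge\Delta+2$ colors, then it has a measurable one, for every Borel probability measure. If the multigraph is simple or has no odd cycles, then $\Delta+1$ colors are enough. The same bounds hold for Baire measurable colorings, and for Borel colorings when the asymptotic separation index is finite. In particular, Vizing's theorem holds Baire measurably, which answers a question of Kechris and Marks.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite loopless multigraph with maximum degree $\Delta$ and maximum edge multiplicity $\pi$. Its chromatic index $\chi'(G)$ equals $\Delta$ when $G$ is bipartite (K\H{o}nig~\cite{Konig}). In general it is at most $\lfloor 3\Delta/2\rfloor$ (Shannon~\cite{Shannon}) and at most $\Delta+\pi$ (Vizing~\cite{Vizing} and Gupta~\cite{Gupta}). A much more precise statement was conjectured by Goldberg and Seymour in the 1970s. Call a multigraph \emph{$k$-thin} if every finite vertex set $S$ of odd size spans at most $k(|S|-1)/2$ edges. This condition is necessary for $\chi'(G)\le k$.

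\begin{theorem}[Chen, Jing and Zang~\cite{CJZ}; see also~\cite{CHYZ}]\label{th:GS}
Every finite $k$-thin multigraph of maximum degree at most $k-1$ has a proper edge-coloring with $k$ colors.
\end{theorem}

By compactness, these results hold for infinite multigraphs of bounded degree. We ask for colorings that are also definable. A \emph{Borel multigraph} $G=(V,E)$ consists of standard Borel spaces $V$ and $E$ and a Borel map that assigns two distinct endpoints to each edge. Degrees are always bounded. Let $\chB(G)$ be the least number of colors in a proper Borel edge-coloring. Kechris, Solecki and Todorcevic~\cite{KST} proved the greedy bound $\chB(G)\le 2\Delta-1$, and Marks~\cite{Marks} showed that it is attained by acyclic graphs.

There are three standard ways around this obstacle. For a Borel probability measure $\mu$ on $V$, let $\chi'_\mu(G)$ be the least value of $\chB$ obtainable by deleting a $\mu$-null Borel union of components. When $\mu$ is invariant, the pair $(G,\mu)$ is called a \emph{graphing}. For a compatible Polish topology $\tau$ on $V$, define $\chi'_\tau(G)$ in the same way, with meager sets in place of null sets. Finally, one can restrict the geometry of $G$.

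\begin{definition}[Conley, Jackson, Marks, Seward and Tucker-Drob~\cite{CJMST}]
The \emph{asymptotic separation index} $\asi(G)$ is the least $s$ with the following property (or $\infty$ if there is none). For every $R$, there is a Borel partition of $V$ into $s+1$ sets, each of which induces only finite components in the graph $G^R$ that joins vertices at distance at most $R$.
\end{definition}

The starting point of this paper is the following result.

\begin{theorem}[Cs\'oka, Lippner and Pikhurko~\cite{CLP}]\label{th:CLP}
Every simple graphing satisfies $\chi'_\mu(G)\le\Delta+O(\sqrt\Delta)$, and $\chi'_\mu(G)\le\Delta+1$ if it has no odd cycles.
\end{theorem}

Greb\'\i k and Pikhurko~\cite{GP} improved this to $\chi'_\mu(G)\le\Delta+\pi$ for all graphings. Greb\'\i k~\cite{Grebik} removed the invariance of $\mu$ for simple graphs. Bernshteyn, Bowen and Weilacher~\cite{BBW} recently proved Shannon's bound for $\chi'_\mu$ and $\chi'_\tau$. In the Borel setting, Bowen and Weilacher~\cite{BoW} obtained $\chB(G)\le\Delta+\asi(G)$ for graphs without odd cycles, and Qian and Weilacher~\cite{QW,QWnote} obtained $\chB(G)\le\chi'(G)+\pi\asi(G)$ in general. For simple graphs, these two results give $\chi'_\tau(G)\le\Delta+1$ and $\chi'_\tau(G)\le\Delta+2$ respectively. Whether $\chi'_\tau(G)\le\Delta+1$ for all simple graphs is the part of a problem of Kechris and Marks~\cite[Problem 6.13]{KM} that was left open in~\cite{Grebik}.

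Our main result is as follows.

\begin{theorem}\label{th:main}
Let $G$ be a Borel multigraph of maximum degree $\Delta$, and let
\[
k:=\begin{cases}
\Delta+1,&\text{if $G$ is simple or has no odd cycles,}\\
\max\{\Delta+2,\chi'(G)\},&\text{otherwise.}
\end{cases}
\]
Then
\begin{enumerate}
\item[(a)] $\chi'_\mu(G)\le k$ for every Borel probability measure $\mu$;
\item[(b)] $\chi'_\tau(G)\le k$ for every compatible Polish topology $\tau$;
\item[(c)] $\chB(G)\le k$ if $\asi(G)<\infty$.
\end{enumerate}
\end{theorem}

Thus measurability costs nothing once $\Delta+2$ colors are available, and it never costs more than two colors. For multigraphs, part (a) is new even when $\mu$ is invariant. For example, if each edge of a $d$-regular bipartite simple graphing, $d\ge2$, is replaced by $m$ parallel edges, then the bounds above give $dm+m$ colors, while Theorem~\ref{th:main} gives $dm+1$. For simple graphs, part (a) recovers Greb\'\i k's theorem, part (b) completes the solution of the Kechris--Marks problem, and part (c) removes the term $\asi(G)$ from the bound $\Delta+1+\asi(G)$ of~\cite{QW}.

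\begin{remark}
For every $\Delta\ge2$ there is a $\Delta$-regular acyclic graphing with no measurable perfect matching; see Kun~\cite{Kun}. So $\Delta+1$ cannot be lowered in part (a), even in the absence of odd cycles.
\end{remark}

The best conceivable statement would have $k=\max\{\Delta+1,\chi'(G)\}$ for all multigraphs. We do not prove this. Theorem~\ref{th:main} misses it by one color when $G$ has both parallel edges and odd cycles and $\chi'(G)\le\Delta+1$. We reduce that case to the following finite strengthening of Theorem~\ref{th:GS}; see Remark~\ref{rm:conj}.

\begin{conjecture}\label{cj}
Theorem~\ref{th:GS} remains true if one vertex is allowed to have degree $k$.
\end{conjecture}

We derive Theorem~\ref{th:main} from a version that tolerates some vertices of larger degree. A vertex set is \emph{$r$-sparse} if its elements are at pairwise distances greater than $r$.

\begin{theorem}\label{th:sparse}
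For all $d,s\ge1$ there is $r_0$ with the following property. Let $G$ be a Borel multigraph of maximum degree at most $d+1$ whose vertices of degree $d+1$ form an $r_0$-sparse set. Suppose that $k=d+1$ and $G$ is simple or has no odd cycles, or that $k=d+2$ and $G$ is $k$-thin. Then $\chi'_\mu(G)\le k$ for every Borel probability measure $\mu$, and $\chB(G)\le k$ if $\asi(G)\le s$.
\end{theorem}

Parts (a) and (c) of Theorem~\ref{th:main} follow by taking $d=\Delta$ or $d=k-2$. Part (b) follows from (c), because $\asi\le1$ on a comeager Borel union of components~\cite[Theorem 4.8(b)]{CJMST}. For simple graphings, Theorem~\ref{th:sparse} is the statement that~\cite[Theorem 1.9]{CLP} gives conditionally on the pre-coloring conjecture of that paper. We do not use or prove that conjecture.

The outline of the proof comes from~\cite{CLP}: remove one matching at a time, keep the vertices of excess degree sparse, and treat small obstructions, called stumps, separately. We contract stumps rather than delete their edges, and fill them in by Theorem~\ref{th:GS}. Contraction of dense odd sets combined with removal of matchings was used for finite multigraphs by Plantholt~\cite{Plantholt}. Two further ingredients are needed. One is a construction of the matchings that does not need an invariant measure. The other is a trace of simplicity, called a port structure, that survives contraction.

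Sections~\ref{se:notation} and~\ref{se:basic} contain notation and quoted results. Section~\ref{se:induction} gives the induction, assuming a matching theorem and an extension lemma. The matching theorem is proved in Sections~\ref{se:matching} and~\ref{se:approx}, and the extension lemma in Section~\ref{se:extension}. Section~\ref{se:application} deduces the definable forms of the Vizing--Gupta and Shannon bounds.

\section{Some notation}\label{se:notation}

From now on, \emph{graph} means loopless multigraph of bounded degree. We write $[k]=\{1,\dots,k\}$. For disjoint vertex sets $S$ and $T$ of a graph $H=(V,E)$, let $e(S)$ be the number of edges inside $S$, let $e(S,T)$ be the number of edges between $S$ and $T$, and let $\partial S$ be the set of edges with exactly one end in $S$. We call $S$ \emph{odd} if it is finite of odd size, and \emph{connected} if $H[S]$ is connected.

The set of vertices within distance $t$ of $S$ is $N_t(S)$. When degrees are at most $d+1$, a ball of radius $t$ has at most $b(t):=(d+1)^{t+1}$ vertices. A pair $(H,J)$, where $J\subseteq V$, is \emph{$d$-bounded} if degrees are at most $d+1$ on $J$ and at most $d$ elsewhere. Its vertices of degree $d+1$ are \emph{full}.

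The set of vertices covered by a matching $M$ is $V(M)$. An \emph{alternating path} starts at an uncovered vertex and uses edges outside and inside $M$ in turn; length $0$ is allowed. It is \emph{augmenting} if it ends at another uncovered vertex. To \emph{flip} a path is to replace $M$ by its symmetric difference with the edge set of the path. A vertex \emph{misses} a color if no edge at it has that color.

\section{Basic properties of Borel graphs}\label{se:basic}

A Borel graph of bounded degree has a proper Borel vertex coloring with finitely many colors, and each of its Borel independent sets extends to a maximal one that is Borel~\cite{KST}. We apply this to powers of a graph and to intersection graphs of connected sets of bounded size. Choices among finitely many options can be made in a Borel way by the Lusin--Novikov theorem, and we do so without comment.

A measure $\mu$ is \emph{quasi-invariant} for $H$ if the components that meet a null set have null union. Every probability measure is absolutely continuous with respect to a quasi-invariant one. Indeed, split $E$ into finitely many Borel matchings, let $g_1,g_2,\dots$ list the group generated by the corresponding involutions, and take $\sum_n2^{-n}(g_n)_*\mu$. So it is enough to treat quasi-invariant $\mu$. For such $\mu$ and fixed $t$, absolute continuity gives
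\begin{equation}\label{eq:ac}
\mu(N_t(A))\to0\quad\text{as}\quad\mu(A)\to0.
\end{equation}

Fix $s\ge1$ for the rest of the paper. All constants may depend on it.

\begin{definition}
A Borel graph $H$ is \emph{tame} if it is equipped with a quasi-invariant Borel probability measure (the \emph{measure case}), or if $\asi(H)\le s$ (the \emph{separation case}). In the measure case, all conclusions about $H$ are meant to hold after deleting a null Borel union of components.
\end{definition}

Borel spanning subgraphs of a tame graph are tame. So is the graph obtained by contracting a Borel family of disjoint connected sets of size at most some $\ell$, keeping parallel edges and deleting loops. In the measure case we push the measure forward. In the separation case we represent each contracted set by one of its vertices and use the following fact:
\begin{equation}\label{eq:lift}
\text{vertices whose images are within distance $R$ are within distance $(R+1)\ell$.}
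\end{equation}

We need two definable forms of the Lov\'asz Local Lemma. Consider a Borel family of constraints on maps $V\to[b]$. Each constraint has a finite domain in $V$ and forbids some maps on that domain. Suppose that each constraint forbids at most a fraction $p$ of these maps, and that its domain meets the domains of at most $a$ other constraints.

\begin{theorem}[Bernshteyn~\cite{Ber}; Bernshteyn and Weilacher~\cite{BeW}]\label{th:LLL}
Let $H$ be tame and let the domains have uniformly bounded diameters in $H$. Assume that $p(a+1)^8\le2^{-15}$ in the measure case, and that $p(a+1)^{s+1}\le \mathrm e^{-s-1}$ in the separation case. Then some Borel map $V\to[b]$ satisfies all constraints.
\end{theorem}

We also use two standard facts about matchings in a finite graph $F$; see~\cite{LP}. The first is a form of Tutte's theorem, and the second is part of the Gallai--Edmonds theorem.
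\begin{enumerate}
\item[(M1)] A vertex set $A$ is covered by some matching provided that, for every vertex set $T$, at most $|T|$ odd components of $F-T$ lie inside $A$.
\item[(M2)] Let $M$ be a matching with no augmenting path, and let $O$ be the set of last vertices of alternating paths of even length. Then, in each component of $F[O]$, all vertices but one are matched by $M$ within that component.
\end{enumerate}

\section{The main induction}\label{se:induction}

Contraction creates parallel edges. The next notion records that they came from a simple graph.

\begin{definition}
A \emph{port structure} on a graph partitions the edges at each vertex into classes, called the \emph{ports} of that vertex, so that no two edges share a port at both ends. Given a coloring of the edges, a \emph{repeat} at a vertex is a pair of edges at that vertex with the same color. The coloring \emph{respects ports} if no repeat lies in a single port.
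\end{definition}

A simple graph has the port structure with one port per vertex, and then respecting ports means being proper. Port structures pass to subgraphs. They also pass to contractions: the ports of a contracted set $S$ are the non-empty intersections of $\partial S$ with the ports of the vertices of $S$.

\begin{theorem}\label{th:induction}
For every $d\ge1$ there is $r_0(d)$ such that the following holds. Let $H$ be tame, let $J$ be Borel and $r_0(d)$-sparse, and let $(H,J)$ be $d$-bounded.
\begin{enumerate}
\item[(O)] If $H$ has no odd cycles, then it has a proper Borel edge-coloring with $k=d+1$ colors.
\item[(T)] If $H$ is $k$-thin for $k=d+2$, then it has a proper Borel edge-coloring with $k$ colors.
\item[(P)] If $H$ is $k$-thin for $k=d+1$ and has a Borel port structure, then some Borel map $E\to[k]$ respects ports, has at most one repeat at each vertex, and has no repeat at any non-full vertex of $J$.
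\end{enumerate}
\end{theorem}

This implies Theorem~\ref{th:sparse}, with $J$ the set of full vertices. For simple graphs we use (P) with one port per vertex. Such a graph is $(d+1)$-thin, because a finite simple graph whose vertices of maximum degree $d+1$ are independent has chromatic index $d+1$~\cite{Fournier}.

The matching removed at each step comes from the following result.

\begin{theorem}\label{th:matching}
For all $d\ge2$ and $r\ge1$ there are integers $r_1$ and $D\ge2d$ with the following property. Let $H$ be tame, let $J$ be Borel and $r_1$-sparse, and let $(H,J)$ be $d$-bounded. Suppose that every connected odd set $S$ of at most $D$ vertices, all of degree at least $d$, satisfies
\begin{equation}\label{eq:cut}
|\partial S|\ge\begin{cases}d-1,&\text{if $S$ contains a full vertex,}\\ d,&\text{otherwise.}\end{cases}
\end{equation}
Then there is a Borel matching such that the set $X$ of uncovered vertices of degree at least $d$ is disjoint from $J$, and $X\cup J$ is $r$-sparse.
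\end{theorem}

\subsection{Stumps}

We arrange~\eqref{eq:cut} by contraction. Fix $d\ge2$ and $D\ge2d$, and put
\[
\lambda:=d+1/D,\qquad D':=2(d+2)D.
\]
In this subsection, $(H,J)$ is a $d$-bounded Borel pair and $J$ is $D'$-sparse. For a finite set $S$, let
\begin{equation}\label{eq:q}
q(S):=\lambda|S|-2e(S)=\frac{|S|}{D}+\sum_{v\in S}(d-\deg v)+|\partial S|.
\end{equation}

\begin{definition}
A \emph{stump} is a connected odd set $S$ with $q(S)<\lambda$.
\end{definition}

This differs from the definition in~\cite{CLP} but plays the same role. Single vertices are not stumps.

\begin{lemma}\label{lm:size}
Every stump $S$ satisfies $|S|<D'$, $|S\cap J|\le1$ and $|\partial S|\le d-1$.
\end{lemma}

\begin{proof}
If $|S\cap J|\ge2$, then the balls of radius $D'/2$ in $H[S]$ around the vertices of $S\cap J$ are disjoint, and each has at least $D'/2$ vertices. So in any case $|S\cap J|\le1+2|S|/D'\le1+|S|/(2D)$. By~\eqref{eq:q}, we get $d+1>q(S)\ge|S|/(2D)-1$. Hence $|S|<D'$, which gives $|S\cap J|\le1$.

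Both sides of the inequality $2e(S)>d(|S|-1)$ are even, so $2e(S)\ge d(|S|-1)+2$. Thus $|\partial S|\le d|S|+1-2e(S)\le d-1$.
\end{proof}

By Lemma~\ref{lm:size}, $q$ takes finitely many values on stumps. Go through them in increasing order. For each value, choose a maximal Borel family of stumps of that value that are disjoint from each other and from all stumps chosen before. The resulting family $\cS$ has the following property:
\begin{equation}\label{eq:greedy}
\text{every stump $Y$ meets some $S\in\cS$ with $q(S)\le q(Y)$.}
\end{equation}
Let $H^*$ be obtained from $H$ by contracting every member of $\cS$.

\begin{lemma}\label{lm:contract}
\leavevmode
\begin{enumerate}
\item[(i)] Every connected odd set $Y$ of $H^*$ with $|Y|\le D$ spans at most $d(|Y|-1)/2$ edges.
\item[(ii)] If $S\in\cS$ and $T\subseteq S$ is non-empty of even size, then $e(T)+e(T,V\setminus S)\le d|T|/2$.
\end{enumerate}
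\end{lemma}

\begin{proof}
(i) Let $q^*$ be the function~\eqref{eq:q} in $H^*$, and suppose that $q^*(Y)<\lambda$. Let $S_1,\dots,S_m$, where $m\ge0$, be the contracted sets in $Y$. The preimage $Y'$ of $Y$ in $H$ is connected and odd, and
\[
q(Y')=q^*(Y)-\sum_{i=1}^m(\lambda-q(S_i)).
\]
This is less than $\lambda$ and less than every $q(S_i)$. Since $Y'$ meets no other member of $\cS$, this contradicts~\eqref{eq:greedy}. So, in $H^*$, we have $2e(Y)\le\lambda(|Y|-1)<d(|Y|-1)+1$.

(ii) Every component $C$ of $H[S\setminus T]$ has $\partial C\ne\emptyset$ and at most one full vertex, so $q(C)>0$ by~\eqref{eq:q}. Some component $C$ is odd. It satisfies $q(C)\ge q(S)$, since otherwise it would be a stump violating~\eqref{eq:greedy}. Summing over the components gives
\[
q(S\setminus T)\ge q(S)=q(S\setminus T)+q(T)-2e(T,S\setminus T),
\]
that is, $2e(T)+2e(T,S\setminus T)\ge\lambda|T|$. Summing degrees over $T$ gives
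\[
4e(T)+2e(T,S\setminus T)+2e(T,V\setminus S)\le2d|T|+2.
\]
Hence $2e(T)+2e(T,V\setminus S)<d|T|+2$. Both sides are even, and (ii) follows.
\end{proof}

The next lemma, proved in Section~\ref{se:extension}, undoes the contraction.

\begin{lemma}\label{lm:extension}
Let $k\ge d+1$, let $H$ be $k$-thin, and let $S\in\cS$. Let $c:\partial S\to[k]$.
\begin{enumerate}
\item[(i)] Suppose that $c$ is injective and all degrees in $S$ are at most $k-1$. Then $c$ extends to the edges inside $S$ with no repeat at any vertex of $S$.
\item[(ii)] Let $k=d+1$ and let $H$ have a port structure. Suppose that $c$ is injective, or that $S$ has no full vertex and $c$ has exactly one pair of equal colors, on edges that do not share a port at a vertex of $S$. Then $c$ extends to the edges inside $S$ so that, at the vertices of $S$, it respects ports and has at most one repeat in total.
\end{enumerate}
\end{lemma}

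\subsection{Proof of Theorem~\ref{th:induction}}

We use induction on $d$. For $d=1$, take $r_0(1)=2$. Every component then has at most two edges, so there is a proper Borel coloring with two colors.

Let $d\ge2$ and $r:=r_0(d-1)\ge2$. Take $r_1$ and $D$ from Theorem~\ref{th:matching}, and set $r_0(d):=(r_1+1)D'$.

In case (O), put $H^*:=H$ and $J^*:=J$. Let $S$ be as in Theorem~\ref{th:matching}. It has at most one full vertex, and it has a bipartition with $|S_1|>|S_2|$. Then $|\partial S|\ge\sum_{v\in S_1}\deg v-\sum_{v\in S_2}\deg v$, which gives~\eqref{eq:cut}.

In cases (T) and (P), let $H^*$ be the contraction defined above and let $J^*$ be the image of $J$. By Lemma~\ref{lm:size} and~\eqref{eq:lift}, the pair $(H^*,J^*)$ is $d$-bounded and $J^*$ is $r_1$-sparse. Condition~\eqref{eq:cut} holds in $H^*$ by Lemma~\ref{lm:contract}(i).

In all cases, apply Theorem~\ref{th:matching} to $(H^*,J^*)$ to get a matching $M$ and a set $X$. Put $H':=H^*-M$ and $J':=J^*\cup X$. Then $H'$ is tame, $J'$ is $r$-sparse, and $(H',J')$ is $(d-1)$-bounded. Moreover,
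\begin{equation}\label{eq:passive}
\text{a vertex of $J^*$ of degree at most $d$ in $H^*$ has degree at most $d-1$ in $H'$.}
\end{equation}

We check that $H'$ is $d$-thin, and hence $(k-1)$-thin, in cases (T) and (P). Every odd set has an odd component, and each of its other components $C$ spans at most $d|C|/2$ edges of $H'$. So it suffices to consider connected odd sets $Y$. If $|Y|\le D$, use Lemma~\ref{lm:contract}(i). If $|Y|>D\ge2d$, then $|Y\cap J'|\le|Y|/2$ because $J'$ is $2$-sparse. The degrees in $Y$ therefore sum to at most $(d-1)|Y|+|Y|/2\le d(|Y|-1)$.

Thus the same case of the theorem applies to $(H',J')$, and gives a coloring with $k-1$ colors. Give the edges of $M$ the color $k$. This finishes case (O). In case (T), we have a proper coloring of $H^*$, and we extend it into each $S\in\cS$ by Lemma~\ref{lm:extension}(i).

In case (P), the coloring of $H^*$ respects ports and has at most one repeat at each vertex. By~\eqref{eq:passive}, it has no repeat at a non-full vertex of $J^*$. In particular, it is injective on $\partial S$ whenever $S\in\cS$ meets $J$. If $S$ contains a non-full vertex of $J$, then it has no full vertex, and we extend by Lemma~\ref{lm:extension}(i). For every other $S\in\cS$ we use Lemma~\ref{lm:extension}(ii). The resulting coloring of $H$ is as required.\qed

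\begin{remark}\label{rm:conj}
The graph $H'$ above is $d$-thin. So case (T) needs $k=d+2$, rather than $k=d+1$, only to apply Lemma~\ref{lm:extension}(i) to a stump with a full vertex. Conjecture~\ref{cj} gives that lemma, by the same proof, when one vertex of $S$ has degree $k$. Hence the conjecture implies Theorem~\ref{th:main} with $k=\max\{\Delta+1,\chi'(G)\}$ for all $G$.
\end{remark}

\section{Proof of Theorem~\ref{th:matching}}\label{se:matching}

We combine a sequence of matchings, each of which is good on part of the graph. Two matchings differ along disjoint paths and cycles, and we cut the long paths at a sparse set of points. In the measure case the sequence comes from the next result, which is proved in Section~\ref{se:approx}.

\begin{theorem}\label{th:approx}
Let $H$ be a Borel graph of maximum degree at most $d$, where $d\ge1$, with a quasi-invariant probability measure $\mu$. Let $Z$ be a Borel set such that
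\begin{equation}\label{eq:oddcut}
|\partial S|\ge d\quad\text{for every connected odd }S\subseteq Z.
\end{equation}
Then there are Borel matchings $M$ with $\mu(Z\setminus V(M))$ arbitrarily small.
\end{theorem}

\subsection{Combining two matchings}

In this subsection, $H$ is tame and has maximum degree at most $d+1$. The first lemma is a routine use of the Local Lemma; compare the results on independent complete sections in~\cite{BeW,BBW}.

\begin{lemma}\label{lm:transversal}
For every $t\ge1$ there is $m=m(d,t)$ with the following property. From each member of a Borel family of disjoint $m$-element vertex sets of uniformly bounded diameter, one can choose a vertex so that the chosen vertices form a $t$-sparse Borel set.
\end{lemma}

\begin{proof}
Let $b=b(t)$. Given a map $V\to[b]$, call $v$ \emph{good} if $v$ has value $1$ and no other vertex of $N_t(v)$ does. Good vertices form a $t$-sparse set. For a uniformly random map, each vertex is good with probability at least $b^{-1}(1-1/b)^{b-1}\ge1/(3b)$.

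For each set $A$ in the family, impose the constraint, with domain $N_t(A)$, that $A$ contains a good vertex. At least $m/b(2t)$ vertices of $A$ have pairwise disjoint $t$-balls. So we can take $p=(1-1/(3b))^{m/b(2t)}$ and $a=m\,b(2t)$. For large $m$, Theorem~\ref{th:LLL} applies. Choose one good vertex in each $A$.
\end{proof}

\begin{lemma}\label{lm:merge}
Let $L\ge10\,m(d,t)$. Let $Z,W,F$ be Borel vertex sets and let $M,\hM$ be Borel matchings. Suppose that $\hM$ covers $Z\cap N_L(W)$, and that every path of length at most $L$ has at most $L/10$ vertices in $F$. Then there are a $t$-sparse Borel set $X\subseteq V\setminus F$ and a Borel matching that differs from $M$ only inside $N_L(W)$ and covers
\[
\big(Z\cap(W\cup V(M))\big)\setminus X.
\]
\end{lemma}

\begin{proof}
For $u\in(Z\cap W)\setminus V(M)$, the component $P_u$ of $u$ in $M\bigtriangleup\hM$ is a finite or infinite alternating path starting at $u$. Flip all such paths of length at most $L$. A vertex that becomes uncovered lies in $N_L(W)\setminus V(\hM)$, and hence outside $Z$.

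For the remaining $u$, the initial segments of $P_u$ of length $\lfloor L/2\rfloor$ are pairwise disjoint. Each has at least $L/4-L/10\ge m(d,t)$ vertices that are outside $F$ and at even distance from $u$ along $P_u$. Take the first $m(d,t)$ of these and choose one of them, $x_u$, by Lemma~\ref{lm:transversal}. Flip the part of $P_u$ from $u$ to $x_u$. Every vertex of that part except $x_u$ is now covered. Let $X$ consist of the vertices $x_u$.
\end{proof}

To check the hypothesis on $F$, we use the following bound. If $Y$ is $t'$-sparse, $t'>2t$, and $P$ is a path of length at most $L$, then
\begin{equation}\label{eq:path}
|V(P)\cap N_t(Y)|\le b(t)\Big(1+\frac{L}{t'-2t}\Big).
\end{equation}
Indeed, a subpath of length at most $t'-2t$ meets $N_t(y)$ for at most one $y\in Y$.

\subsection{The construction}

Given $d$ and $r$, define
\begin{align*}
t&:=2r+20\,b(r), & L&:=10\,m(d,r)+20\,b(r),\\
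t_n&:=2t+40\cdot2^n\,b(t)\quad(n\ge0), & L_n&:=10\,m(d,t_n)+20n\,b(t)\quad(n\ge1),\\
D&:=d\,b(t_0), & r_1&:=\max\{t_0,\,2L+4\}.
\end{align*}
Let $(H,J)$ be as in Theorem~\ref{th:matching}. All distances are measured in $H$.

\medskip\noindent\emph{The vertices to be covered.}
Extend $J$ to a maximal $t_0$-sparse Borel set $X_0$. As in~\cite{CLP}, we allow errors at the new points. Put $K:=X_0\setminus J$, and let $Z$ be the set of vertices outside $K$ of degree at least $d$.

We claim that~\eqref{eq:cut} holds for every connected odd $S\subseteq Z$ with $|S\cap J|\le1$. We may assume that $|\partial S|\le d-1$. Every vertex of $S$ is within distance $t_0$ of $X_0$. Since $S\cap K=\emptyset$, it is within distance $t_0$ of $S\cap J$ or of the inner end of an edge of $\partial S$. So $|S|\le d\,b(t_0)=D$, and~\eqref{eq:cut} holds by assumption.

Obtain $H^\circ$ by deleting one edge at each full vertex, and let $Z^\circ:=Z\setminus N_1(J)$. Then $H^\circ$ has maximum degree at most $d$. No deleted edge meets $Z^\circ$, so $Z^\circ$ satisfies~\eqref{eq:oddcut} in $H^\circ$.

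\medskip\noindent\emph{The auxiliary matchings.}
We construct Borel sets $W_1,W_2,\dots$ with union $V$, and Borel matchings $\hM_1,\hM_2,\dots$, such that
\begin{gather}
\hM_n\text{ covers }Z^\circ\cap N_{L_n}(W_n),\label{eq:W1}\\
\text{each vertex lies in $N_{L_n}(W_n)$ for only finitely many $n$.}\label{eq:W2}
\end{gather}

In the separation case, let $R:=2\max\{L_1,\dots,L_{s+1}\}+2$. Take a Borel partition $W_1,\dots,W_{s+1}$ such that each $H^R[W_n]$ has finite components, and let all later $W_n$ and $\hM_n$ be empty. For fixed $n$, the sets $N_{L_n+1}(C)$, where $C$ ranges over these components, are finite and disjoint. Inside each of them, (M1) gives a matching of $H^\circ$ that covers $Z^\circ\cap N_{L_n}(C)$. Indeed, each odd component counted in (M1) sends at least $d$ edges to $T$, and $T$ receives at most $d|T|$ edges. Let $\hM_n$ be the union of these matchings.

In the measure case, use Theorem~\ref{th:approx} and~\eqref{eq:ac} to choose $\hM_n$ so that $U_n:=Z^\circ\setminus V(\hM_n)$ satisfies $\mu(N_{L_n+L_{n+1}}(U_n))\le2^{-n}$. Put a vertex $v$ into $W_n$ if $n$ is the least index with $v\notin N_{L_n}(U_n)$. Such an index exists for almost every $v$, and~\eqref{eq:W1} holds. Also $W_{n+1}\subseteq N_{L_n}(U_n)$, so $\mu(N_{L_{n+1}}(W_{n+1}))\le2^{-n}$. The Borel--Cantelli Lemma gives~\eqref{eq:W2}.

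\medskip\noindent\emph{Covering most of $Z^\circ$.}
Start with $M_0:=\emptyset$. Suppose that we have $M_{n-1}$ and sets $X_0,\dots,X_{n-1}$, where $X_i$ is $t_i$-sparse. Let $F_n:=N_t(X_0\cup\dots\cup X_{n-1})$. By~\eqref{eq:path}, a path of length at most $L_n$ has at most
\[
n\,b(t)+\sum_{i<n}\frac{L_n}{40\cdot2^i}\le\frac{L_n}{10}
\]
vertices in $F_n$. Apply Lemma~\ref{lm:merge} to $t_n,L_n,Z^\circ,W_n,F_n,M_{n-1},\hM_n$. We get a matching $M_n$ and a $t_n$-sparse set $X_n$ disjoint from $F_n$.

The set $Y:=\bigcup_{n\ge0}X_n$ is $t$-sparse. By induction, $M_n$ covers all vertices of $Z^\circ\setminus Y$ in $W_1\cup\dots\cup W_n$. By~\eqref{eq:W2}, the matchings $M_n$ stabilize at every vertex. Their limit $M_\infty$ is a Borel matching that covers $Z^\circ\setminus Y$.

\medskip\noindent\emph{Covering the vertices near $J$.}
The balls $N_{L+2}(x)$, $x\in J$, are disjoint. Each contains a matching that covers $Z\cap N_{L+1}(x)$. Otherwise, (M1) would give a subset $T$ of the ball and $|T|+1$ odd components, each satisfying~\eqref{eq:cut} and sending all its boundary edges to $T$. The ball has at most one full vertex, so counting these edges would give $d(|T|+1)\le d|T|+1$. This is impossible for $d\ge2$.

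Let $\hM$ be the union of these matchings. By~\eqref{eq:path}, a path of length at most $L$ has at most $b(r)+L/20\le L/10$ vertices in $N_r(Y)$. Apply Lemma~\ref{lm:merge} to $r,L,Z,N_1(J),N_r(Y),M_\infty,\hM$. We get a matching $M$ and an $r$-sparse set $X'$ disjoint from $N_r(Y)$. Every vertex of degree at least $d$ that is not covered by $M$ lies in $(Y\setminus J)\cup X'$. Since $J\subseteq Y$ and $Y\cup X'$ is $r$-sparse, Theorem~\ref{th:matching} follows.\qed

\section{Almost perfect matchings via the Gallai--Edmonds theorem}\label{se:approx}

Here we prove Theorem~\ref{th:approx}. For invariant measures, related results were obtained by Cs\'oka and Lippner~\cite{CL} and by Bencs and M\'esz\'aros~\cite{BM}. We need a quantitative statement that can be transferred to other measures.

\subsection{Invariant measures}

\begin{lemma}\label{lm:invariant}
For all $d\ge1$ and $\delta>0$ there is $L$ with the following property. Let $H$ be a Borel graph of maximum degree at most $d$ with an invariant $\sigma$-finite measure $\nu$, and let $Z$ satisfy~\eqref{eq:oddcut}. Let $M$ be a Borel matching and let $U$ be a Borel set of uncovered vertices. Write $R_t$ for the set of last vertices of alternating paths that start in $U$ and have even length at most $t$. Suppose that no augmenting path of length at most $L$ starts in $U$, that $R_L\subseteq Z$, and that $\nu(R_L)\le2$. Then $\nu(U)\le\delta$.
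\end{lemma}

\begin{proof}
Take an integer $n\ge(2d+4)/\delta$. Let $\ell_0:=0$, $\ell_{i+1}:=2n(\ell_i+1)$ and $L:=\ell_n$. There is $i<n$ such that the sets
\[
R:=R_{\ell_i},\qquad R':=R_{\ell_{i+1}},\qquad Q:=R'\setminus R
\]
satisfy $\nu(Q)\le2/n$. Let $A:=N_1(R)\setminus R'$, so that $\nu(A)\le2d$. Let $B$ be the set of vertices of $R$ that are not matched by $M$ to a vertex of $R'$. Note that $U\subseteq B$.

\begin{claim}\label{cl:lower}
We have $\nu(B)\ge\nu(U)+\nu(A)-\nu(Q)$.
\end{claim}

\begin{proof}
Let $a\in A$. Take an alternating path $P$ of even length at most $\ell_i$ from $U$ to a neighbor of $a$. If $a$ lies on $P$, then it is in an odd position, so it is matched to a vertex of $R$. Otherwise $P$ extends to $a$. The extended path is not augmenting, so $a$ is matched to a vertex outside $P$. That vertex lies in $R_{\ell_i+2}\subseteq R'$. Thus $M$ maps $A$ injectively into $Q\cup(B\setminus U)$.
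\end{proof}

\begin{claim}\label{cl:one}
A connected set $C\subseteq R$ with $|C|\le2n$ contains at most one vertex of $B$.
\end{claim}

\begin{proof}
For each vertex of $C$, choose a path witnessing that it lies in $R$. Let $W$ be the union of the vertex sets of these paths, so $|W|\le\ell_{i+1}$. The restriction of $M$ to the finite graph $H[W]$ covers $W\setminus U$ and has no augmenting path. The set $O$ from (M2) satisfies $C\subseteq O\subseteq R'$. Hence $C$ lies in one component of $H[O]$, and no vertex of $B\cap C$ is matched within that component. By (M2), there is at most one such vertex.
\end{proof}

For $v\in B$, let $C_v$ be its component in $H[R]$. Let $B_1$ consist of those $v$ with $|C_v|\ge n$. For each $v\in B_1$, choose a connected $n$-element subset of $C_v$ containing $v$. These subsets are disjoint by Claim~\ref{cl:one}, so $\nu(B_1)\le2/n$.

For $v\in B\setminus B_1$, the same claim gives $C_v\cap B=\{v\}$. Let $B_2$ consist of those $v\in B\setminus B_1$ for which $C_v$ has a neighbor in $Q$. Then $\nu(B_2)\le d\,\nu(Q)$.

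Finally, let $v\in B_3:=B\setminus(B_1\cup B_2)$. All edges of $\partial C_v$ lead to $A$. Every vertex of $C_v\setminus\{v\}$ is matched into $R'$, and therefore within $C_v\setminus\{v\}$. So $C_v$ is odd, and it sends at least $d$ edges to $A$ by~\eqref{eq:oddcut}. Degrees in $A$ are at most $d$, so invariance gives $\nu(B_3)\le\nu(A)$.

Combining these three bounds with Claim~\ref{cl:lower}, we get $\nu(U)\le2/n+(d+1)\nu(Q)\le\delta$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:approx}}

We pass to the Maharam extension~\cite{Maharam}. After deleting a null union of components, there is a positive Borel function $\rho$ on pairs of vertices in a common component such that
\[
\rho(x,y)\rho(y,z)=\rho(x,z)\qquad\text{and}\qquad\mu(\phi(A))=\int_A\rho(x,\phi(x))\,\mathrm d\mu(x)
\]
for every Borel injection $\phi:A\to V$ that keeps each vertex in its component. This is the Radon--Nikodym cocycle; see~\cite[Section~8]{KMi}.

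Define a graph $\widetilde H$ on $V\times(0,\infty)$ as follows: for each edge $xy$ of $H$ and each $a>0$, join $(x,a)$ to $(y,a/\rho(x,y))$. By the first identity, each component of $\widetilde H$ projects isomorphically onto a component of $H$. In particular, $Z\times(0,\infty)$ satisfies~\eqref{eq:oddcut}. By the second identity, the product $\nu$ of $\mu$ and Lebesgue measure is invariant for $\widetilde H$.

Fix $\delta>0$ and take $L$ from Lemma~\ref{lm:invariant}. Split the directed paths of length at most $L$ in $H$ into finitely many Borel classes, say $C$ classes, each consisting of pairwise disjoint paths. Choose a Borel matching $M$ for which $\mu(Z\setminus V(M))$ is within $\delta/(2C)$ of its infimum.

Consider an alternating path of length at most $L$ from a vertex $u\in Z\setminus V(M)$ to a vertex $v$. Call it \emph{useful} if it is augmenting, or if it has even length and either $v\notin Z$ or $\rho(u,v)\le1/2$. Let $U'$ be the set of first vertices of useful paths. In some class, the first vertices of the useful paths have measure at least $\mu(U')/C$. Flipping these paths covers their first vertices and uncovers a subset of $Z$ of at most half their measure. So $\mu(Z\setminus V(M))$ drops by at least $\mu(U')/(2C)$. By the choice of $M$, we have $\mu(U')\le\delta$.

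Let $U:=Z\setminus(V(M)\cup U')$. Apply Lemma~\ref{lm:invariant} in $\widetilde H$ to the lift of $M$ and the set $U\times(0,1]$. Since no useful path starts in $U$, no augmenting path of length at most $L$ starts in $U\times(0,1]$, and $R_L\subseteq Z\times(0,2)$. So the lemma applies and gives $\mu(U)\le\delta$. Hence $\mu(Z\setminus V(M))\le2\delta$.\qed

\section{Proof of Lemma~\ref{lm:extension}}\label{se:extension}

Let $H_S$ be the finite graph on $S\cup\{z\}$ formed by the edges that meet $S$, where the new vertex $z$ replaces the outer ends of all edges of $\partial S$. By Lemma~\ref{lm:size}, $\deg z\le d-1$.

The graph $H_S$ is $k$-thin, and it stays so if one edge is added at $z$. For odd subsets of $S$, this holds because $H$ is $k$-thin. An odd set $T\cup\{z\}$ with $\emptyset\ne T\subseteq S$ spans at most $d|T|/2+1\le k|T|/2$ edges, including the added one, by Lemma~\ref{lm:contract}(ii).

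For part (i), color $H_S$ by Theorem~\ref{th:GS}. The edges at $z$ get distinct colors, so a permutation of the colors makes the coloring agree with $c$.

For part (ii), we first color all edges but one, and then use a version of Vizing's fan.

\medskip\noindent\emph{Coloring all edges but one.}
Suppose first that $c$ is injective. By part (i), we may assume that $S$ has a full vertex $x$. Take an edge $e_0=xy$ inside $S$, and replace it in $H_S$ by a new edge $yz$. The resulting graph is $k$-thin and has maximum degree at most $d$. Color it by Theorem~\ref{th:GS}, and permute the colors to agree with $c$. Let $\gamma$ be the color of the new edge. Delete that edge and restore $e_0$ without a color.

Suppose next that $c(f)=c(f')=\alpha$ for two edges $f\ne f'$. Let $y$ be the end of $f$ in $S$, and let $\gamma$ be a color not used by $c$. Change the color of $f$ to $\gamma$, extend by part (i), and change the color of $f$ back to $\alpha$. This creates at most one repeat, at $y$. We are done unless the port of $f$ at $y$ contains another edge $e_0=xy$ of color $\alpha$. By assumption $e_0\ne f'$, so $x\in S$. Uncolor $e_0$. Now $x$ misses $\alpha$ and at least one other color.

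In both cases, we have a coloring, still called $c$, of all edges that meet $S$ except $e_0=xy$. It has no repeat in $S$, and every vertex of $S$ misses some color. The color $\gamma$ is missed by $y$ and does not occur on $\partial S$. Every color occurs at most once on $\partial S$, except for $\alpha$ in the second case.

\medskip\noindent\emph{The fan.}
Let $x_0:=x$. Choose a color $\beta_0$ missed by $x_0$, with $\beta_0\ne\alpha$ in the second case. Extend this to a maximal sequence of edges $e_i=yx_i$ and colors $\beta_i$, $0\le i\le j$, such that
\begin{itemize}
\item $x_0,\dots,x_j$ are distinct vertices of $S$, and $e_0,\dots,e_j$ lie in one port of $y$;
\item $x_i$ misses $\beta_i$ for $i\le j$, and $c(e_{i+1})=\beta_i$ for $i<j$.
\end{itemize}
To \emph{shift to $i$} means to give $e_h$ the color $\beta_h$ for all $h<i$ and to leave $e_i$ uncolored. This creates no repeat and does not change the set of colors at $y$.

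Let $\beta:=\beta_j$. If the port of the fan has no edge of color $\beta$, then shift to $j$ and give $e_j$ the color $\beta$. This respects ports and creates at most one repeat, at $y$. So assume that this port contains an edge $g$ of color $\beta$. Then no $\beta_i$ equals $\gamma$. By maximality, one of the following two cases holds.

\medskip\noindent\emph{Case 1: $g$ is not in the fan and is parallel to some $e_i$.}
The edges $g$ and $e_i$ share a port at $y$, so they lie in different ports at $x_i$. Either of them can be made the only uncolored edge, without creating a repeat or touching the color $\gamma$. For $e_i$, shift to $i$. For $g$, shift to $j$, uncolor $g$, and give $e_j$ the color $\beta$. Do this for one of the two edges whose port at $x_i$ has no edge of color $\gamma$, and then give that edge the color $\gamma$. This respects ports and creates at most one repeat, at $x_i$.

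\medskip\noindent\emph{Case 2: $g\in\partial S$, or $g=e_{i+1}$ for some $i<j$.}
Regard the edges of $\partial S$ as pendant edges with distinct outer ends, and consider the subgraph formed by the colors $\beta$ and $\gamma$. If $v\in S$ misses one of these colors, then its component is a path $P_v$, possibly trivial, that starts at $v$. Call $P_v$ \emph{blocked} if it ends with an edge of $\partial S$. Exchanging $\beta$ and $\gamma$ on a path that is not blocked keeps the colors on $\partial S$ and creates no repeat.

Suppose that $P_y$ is blocked. Let $n\in\{1,2\}$ be the number of edges of color $\beta$ in $\partial S$, and let $I$ be the set of $h\le j$ such that $x_h$ misses $\beta$. Then $|I|\ge n$. Indeed, $j\in I$; and if $n=2$, then $\beta=\alpha$, so $0\in I$ and $j\ne0$. Blocked paths with different first vertices end in different edges of $\partial S$, all of color $\beta$. One of these edges is used by $P_y$. So there is a least $h\in I$ for which $P_{x_h}$ is not blocked. This path avoids $y$ and all $x_{h'}$ with $h'\in I$ and $h'<h$. Exchange the colors on it. Then $x_h$ misses $\gamma$, and $x_{h'}$ still misses $\beta_{h'}$ for all $h'<h$. Shift to $h$ and give $e_h$ the color $\gamma$.

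Finally, suppose that $P_y$ is not blocked. Then $g=e_{i+1}$, and both $x_i$ and $x_j$ miss $\beta$. Exchange the colors on $P_y$, so that $y$ misses $\beta$ and $g$ has color $\gamma$. If $P_y$ does not end at $x_i$, then shift to $i$ and give $e_i$ the color $\beta$. If it does, then $x_i$ now misses $\gamma$, while $x_j$ still misses $\beta$. Replace $\beta_i$ by $\gamma$, shift to $j$, and give $e_j$ the color $\beta$.

No repeat is created in Case 2, and the lemma is proved.\qed

\section{An application}\label{se:application}

By Theorem~\ref{th:main}, every upper bound on the ordinary chromatic index that is at least $\Delta+2$ holds in all three definable settings. We record the two classical ones.

\begin{corollary}
Let $G$ be a Borel multigraph with maximum degree $\Delta$ and maximum multiplicity $\pi\ge1$. Let $\chi$ denote $\chi'_\mu(G)$ for any Borel probability measure $\mu$, or $\chi'_\tau(G)$ for any compatible Polish topology $\tau$, or $\chB(G)$ if $\asi(G)<\infty$. Then $\chi\le\Delta+\pi$. If $\Delta\ge4$, then also $\chi\le\lfloor3\Delta/2\rfloor$.
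\end{corollary}

\begin{proof}
If $\pi=1$, then $G$ is simple and $\chi\le\Delta+1$ by Theorem~\ref{th:main}. If $\pi\ge2$, then $\max\{\Delta+2,\chi'(G)\}\le\Delta+\pi$ by the Vizing--Gupta theorem. If $\Delta\ge4$, then $\max\{\Delta+2,\chi'(G)\}\le\lfloor3\Delta/2\rfloor$ by Shannon's theorem.
\end{proof}

The first bound contains the main theorems of~\cite{GP} and~\cite{Grebik}. The second is due to Bernshteyn, Bowen and Weilacher~\cite{BBW} for $\chi'_\mu$ and $\chi'_\tau$. For finite asymptotic separation index, they note that it would follow from their Conjecture~1.12 on Borel matchings; the proof above does not need that conjecture.

\begin{thebibliography}{99}
\small

\bibitem{BM} F.~Bencs and A.~M\'esz\'aros, \emph{Atoms of the matching measure}, Electron. J. Probab. \textbf{27} (2022).

\bibitem{Ber} A.~Bernshteyn, \emph{Distributed algorithms, the Lov\'asz Local Lemma, and descriptive combinatorics}, Invent. Math. \textbf{233} (2023), 495--542.

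\bibitem{BBW} A.~Bernshteyn, M.~Bowen and F.~Weilacher, \emph{Measurable matchings in unbalanced graphs}, arXiv:2606.11558.

\bibitem{BeW} A.~Bernshteyn and F.~Weilacher, \emph{Borel versions of the Local Lemma and LOCAL algorithms for graphs of finite asymptotic separation index}, Trans. Amer. Math. Soc. \textbf{378} (2025), 8183--8221.

\bibitem{BoW} M.~Bowen and F.~Weilacher, \emph{Definable K\H{o}nig theorems}, Proc. Amer. Math. Soc. \textbf{151} (2023), 4991--4996.

\bibitem{CHYZ} G.~Chen, Y.~Hao, X.~Yu and W.~Zang, \emph{A short proof of the Goldberg--Seymour conjecture}, arXiv:2407.09403.

\bibitem{CJZ} G.~Chen, G.~Jing and W.~Zang, \emph{Proof of the Goldberg--Seymour conjecture on edge-colorings of multigraphs}, J. Comb. Optim. \textbf{50} (2025), Paper No.~23.

\bibitem{CJMST} C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. \textbf{172} (2023), 3175--3226.

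\bibitem{CL} E.~Cs\'oka and G.~Lippner, \emph{Invariant random perfect matchings in Cayley graphs}, Groups Geom. Dyn. \textbf{11} (2017), 211--243.

\bibitem{CLP} E.~Cs\'oka, G.~Lippner and O.~Pikhurko, \emph{K\H{o}nig's line coloring and Vizing's theorems for graphings}, Forum Math. Sigma \textbf{4} (2016), e27.

\bibitem{Fournier} J.-C.~Fournier, \emph{Colorations des ar\^etes d'un graphe}, Cahiers Centre \'Etudes Recherche Op\'er. \textbf{15} (1973), 311--314.

\bibitem{Grebik} J.~Greb\'\i k, \emph{Measurable Vizing's theorem}, Forum Math. Sigma \textbf{13} (2025); arXiv:2303.16440.

\bibitem{GP} J.~Greb\'\i k and O.~Pikhurko, \emph{Measurable versions of Vizing's theorem}, Adv. Math. \textbf{374} (2020), 107378.

\bibitem{Gupta} R.~P.~Gupta, \emph{The chromatic index and the degree of a graph}, Notices Amer. Math. Soc. \textbf{13} (1966), 719.

\bibitem{KM} A.~S.~Kechris and A.~S.~Marks, \emph{Descriptive graph combinatorics}, manuscript, 2020.

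\bibitem{KMi} A.~S.~Kechris and B.~D.~Miller, \emph{Topics in Orbit Equivalence}, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem{KST} A.~S.~Kechris, S.~Solecki and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem{Konig} D.~K\H{o}nig, \emph{\"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre}, Math. Ann. \textbf{77} (1916), 453--465.

\bibitem{Kun} G.~Kun, \emph{The measurable Hall theorem fails for treeings}, preprint, 2021.

\bibitem{LP} L.~Lov\'asz and M.~D.~Plummer, \emph{Matching Theory}, North-Holland, 1986.

\bibitem{Maharam} D.~Maharam, \emph{Incompressible transformations}, Fund. Math. \textbf{56} (1964), 35--50.

\bibitem{Marks} A.~S.~Marks, \emph{A determinacy approach to Borel combinatorics}, J. Amer. Math. Soc. \textbf{29} (2016), 579--600.

\bibitem{Plantholt} M.~Plantholt, \emph{A combined logarithmic bound on the chromatic index of a multigraph}, arXiv:1012.5003.

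\bibitem{QW} L.~Qian and F.~Weilacher, \emph{Descriptive combinatorics, computable combinatorics, and ASI algorithms}, preprint, 2022.

\bibitem{QWnote} L.~Qian and F.~Weilacher, \emph{Definable Vizing theorems}, unpublished note.

\bibitem{Shannon} C.~E.~Shannon, \emph{A theorem on coloring the lines of a network}, J. Math. Physics \textbf{28} (1949), 148--151.

\bibitem{Vizing} V.~G.~Vizing, \emph{On an estimate of the chromatic class of a $p$-graph}, Diskret. Analiz \textbf{3} (1964), 25--30.

\end{thebibliography}

\end{document}
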